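\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\HH}{{\bf H}}
\newcommand{\gen}{{\bf g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{{\rm Area}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[No boundary branch points]
{Least area surfaces of prescribed genus have no boundary branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a surface of least area among those of a given genus which
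span a smooth Jordan curve in a Riemannian $3$--manifold is an immersion up
to the boundary. In particular, the Douglas--Rad\'o disk of a $C^{1,\alpha}$
curve in $\RR^3$ has no boundary branch points. This was known for real
analytic curves and under convexity or nondegeneracy assumptions. The proof
moves the branch point into the interior and shows that, to leading order,
the change of area solves an elliptic equation to which a Hopf lemma applies.
It follows that a smooth Jordan curve in $\RR^3$ bounds only finitely many
disks of least area.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Least area surfaces}
Minimal surfaces of controlled topology are obtained by minimizing area under
a topological constraint. This is done once in the Plateau problem, and
repeatedly, in small balls, in the min--max theory of Simon and Smith.
De Lellis and Pellandini \cite{DP} proved genus bounds for the latter
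construction (see \cite{K} for a sharper estimate and \cite{WZ} for a recent
application of the theory). Much of their paper concerns the boundary
regularity of a constrained minimizer. As in the work of Almgren and Simon
\cite{AS}, this is derived from a convex hull property, and the authors remark
that they know of no way around such a property. When the topology is left
free, convexity is not needed, by the theorem of Hardt and Simon \cite{HS}.
Here we remove convexity from the oldest of the constrained problems, in which
one minimizes over maps from a fixed surface. We do not treat minimization
in an isotopy class.

Throughout, $M$ is a smooth Riemannian $3$--manifold without boundary,
$\Gamma\subset M$ is a finite union of disjoint Jordan curves of class
$C^{1,\alpha}$, with $0<\alpha<1$, and $\Sigma$ is a compact connected surface
with boundary.

\begin{definition}\label{d:least}
Let $\cC(\Sigma,\Gamma)$ be the set of continuous $W^{1,2}$ maps
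$\Sigma\to M$ whose restriction to $\partial\Sigma$ is a weakly monotone
parametrization of $\Gamma$. A {\em least area surface} is a map $X$ which
minimizes the area in $\cC(\Sigma,\Gamma)$ and is weakly conformal for some
smooth conformal structure on $\Sigma$. A {\em branch point} of $X$ is a
point where $dX=0$.
\end{definition}

Least area disks exist in $\RR^3$ by the theorem of Douglas and Rad\'o, and in
closed manifolds (for contractible curves) by that of Morrey. For higher genus they exist under the
Douglas condition, see \cite{J}. Their smoothness as maps is classical
(\cite{N}, \cite{Ki}, \cite{HH}; see also Chapter 2 of \cite{DHT}).

\begin{theorem}\label{t:classical}
A least area surface is harmonic, and smooth in the interior. It belongs to
$C^1(\Sigma)$ if $M=\RR^3$, and for every $M$ if $\Gamma$ is of class
$C^{2,\alpha}$. It belongs to $C^\infty(\Sigma)$ if $\Gamma$ is smooth.
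\end{theorem}

\subsection{Boundary regularity}
Theorem \ref{t:classical} leaves open whether $X$ is an immersion. Interior
branch points were excluded by Osserman \cite{O}, Gulliver \cite{G1}, Alt
\cite{A} and Gulliver, Osserman and Royden \cite{GOR}; see \cite{G2} for
higher genus. At the boundary the question has been open since then, even for
disks in $\RR^3$ spanning a $C^\infty$ curve; see \cite{W2} and Chapter 6 of
\cite{DHT}. Our main theorem answers it.

\begin{theorem}\label{t:main}
Let $\Gamma\subset M$ be a Jordan curve of class $C^{1,\alpha}$, let $\Sigma$
be orientable, of any genus, and let $X\in C^1(\Sigma)$ be a least area
surface in $\cC(\Sigma,\Gamma)$. Then $dX$ has rank two at every point of
$\Sigma$, including the points of $\partial\Sigma$.
\end{theorem}

By Theorem \ref{t:classical}, the hypothesis $X\in C^1(\Sigma)$ is automatic
when $M=\RR^3$ or $\Gamma\in C^{2,\alpha}$. In $\RR^3$ it is enough that $X$
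minimize among uniformly close maps. The precise statement, which also covers
non--orientable surfaces and several boundary curves, is Theorem
\ref{t:main2}. The conclusion fails for $C^1$ curves, and for $C^\infty$
curves in $\RR^4$ (Section \ref{s:discuss}).

To our knowledge, the previous results are the following. If $\Gamma$ lies on
the boundary of a convex set, the Hopf lemma excludes boundary branch points,
and the Gauss--Bonnet formula does so if $\Gamma$ has small total curvature.
Gulliver and Lesley \cite{GL} treated real analytic curves, and White
\cite{W1} excluded true boundary branch points for such curves in every
codimension. Wienholtz and Tromba used higher variations of the energy to
treat smooth curves under nondegeneracy assumptions at the branch point, see
\cite{DHT} and \cite{Tr}. On the other hand, Gulliver \cite{G3} found a
minimal disk with $C^\infty$ boundary and a boundary branch point to which the
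argument of \cite{GL} does not apply. Whether it minimizes area was left open.
By Theorem \ref{t:main2} it does not, even locally.

Tomi \cite{To} proved that a real analytic curve bounds finitely many least
area disks. Once Theorem \ref{t:main} is known, his argument needs no
analyticity of the curve.

\begin{corol}\label{c:finite}
A smooth Jordan curve in $\RR^3$ bounds only finitely many least area disks,
up to conformal reparametrization.
\end{corol}

\begin{remark}
The surgery which we use is Osserman's, in the form given to it at the
boundary in \cite{GL}. Comparison with two--valued harmonic functions appears,
for interior branch points, in \cite{MW}. The dependence of an energy on the
position of a point of monodromy $-1$ has also been studied for
Aharonov--Bohm operators, see \cite{AFNN}. The new ingredients are the
equation \eqref{e:pde}, the Hopf lemma which follows from it, and a blow--up
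which requires no information on the order of contact of two sheets. The
treatment of false branch points in Section \ref{s:false} follows the ideas of
\cite{GOR} and \cite{G2}.
\end{remark}

\subsection{An example}
Near a boundary branch point the surface turns through an angle of at least
$3\pi$. Two of its sheets are therefore graphs over (almost) the same
half--plane. Let $d$ be half the difference of their heights. Suppose that a
curve of zeros of $d$ ends at the branch point. Then one can cut both sheets
along it and glue them crosswise. Neither the area nor the topology changes,
but the new surface has a crease and cannot be a minimizer. This is the
argument of \cite{O} and \cite{GL}.

Now consider, on the upper half--plane, the harmonic function
$$
d(z)\;=\;\re \exp\big(-e^{-i\pi/8}z^{-1/4}\big)\, ,
$$
which models the situation in \cite{G3}. It vanishes to infinite order at the
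origin. Its zero set is a sequence of disjoint arcs from the positive to the
negative real axis, and none of them reaches the origin. However, the modulus
of the exponential changes by a huge factor along each arc close to the
origin. We can deform the sheets so that they meet along a path from the origin
to the end of an arc where the modulus is small, and then continue along the
arc. Rounding the crease near the other end gains much more area than the
deformation costs.

For a general $d$ we have no such picture of the zero set. Instead, we study
the optimal cost as a function of the point where the cut ends, and show that
it cannot be nonnegative everywhere.

\subsection{Plan of the paper}
Section \ref{s:prel} describes the surface near a branch point and contains
the precise statement, Theorem \ref{t:main2}. Section \ref{s:overview} reduces
its first part to a statement about two minimal graphs, the Twisting Lemma
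(Proposition \ref{p:twist}). The linear version of this lemma is proved in
Sections \ref{s:energy} and \ref{s:hopf}, and the nonlinear one in Section
\ref{s:blowup}. Section \ref{s:false} excludes false branch points. Section
\ref{s:discuss} proves Corollary \ref{c:finite} and discusses the hypotheses.

\section{Preliminaries and statement of the result}\label{s:prel}

\subsection{Notation}
We identify $\RR^2$ with $\CC$ and take principal branches of powers.

\medskip
\begin{tabular}{lll}
$\HH$ && the open upper half--plane;\\
$E(v)$ && the Dirichlet integral $\int|\nabla v|^2$ over the domain of $v$;\\
$\gen(\Sigma)$ && the genus of $\Sigma$;\\
$\partial_q$, $\partial_{\bar q}$ && the complex derivatives in the variable $q$.
\end{tabular}

\subsection{Local minimizers}
\begin{definition}\label{d:local}
A weakly conformal map $X\in\cC(\Sigma,\Gamma)\cap C^1(\Sigma)$ is a
{\em local minimizer} if there is $\eps>0$ such that $\Area(X)\le\Area(Y)$ for
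all $Y\in\cC(\Sigma,\Gamma)$ with $Y=X$ on $\partial\Sigma$ and
$\sup\dist(X,Y)<\eps$.
\end{definition}

The energy is at least twice the area, with equality for conformal maps.
Hence a local minimizer is harmonic, and smooth in the interior. The next
lemma is a version of the expansions of Hartman and Wintner \cite{HW}, see
also \cite{N} and \cite{DHT}. We need a H\"older remainder, so we give a proof
in Appendix \ref{a:normal}.

\begin{lemma}[Normal form]\label{l:normal}
Let $X$ be a local minimizer and $p\in\Sigma$. There are an integer $k\ge1$,
smooth coordinates $(z,x_3)\in\CC\times\RR$ centered at $X(p)$, in which the
metric is euclidean at the origin, and a $C^1$ chart $\zeta$ of $\Sigma$
centered at $p$, such that
\begin{equation}\label{e:normal}
X=\big(\zeta^k,u(\zeta)\big)\, ,\qquad
|u|+|\zeta||\nabla u|\le C|\zeta|^{k+\alpha}\, .
\end{equation}
If $p\in\partial\Sigma$, then $k$ is odd and, near $0$, the image of $\zeta$
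is the closed region above a $C^1$ graph tangent to the real axis at $0$.
\end{lemma}

Thus $p$ is a branch point exactly when $k\ge2$, and $k\ge3$ at a boundary
branch point. Branch points are isolated, and therefore $X$ is injective on
$\partial\Sigma$.

\subsection{Two sheets}\label{ss:sheets}
Fix a branch point $p$. Set $\delta=\alpha/k$ and choose $\beta$ with
\begin{equation}\label{e:beta}
\beta<1\, ,\qquad \beta(1+\delta)>1\, .
\end{equation}
For a small $r_0$ consider the sector
$$
S\;=\;\big\{0<|z|<r_0\, ,\ |\arg z-\pi/2|<\beta\pi/2\big\}
$$
and on it the two roots $\zeta_1(z)=z^{1/k}$ and
$\zeta_2(z)=e^{2\pi i/k}z^{1/k}$. Their images are disjoint and correspond to
interior points of $\Sigma$. (At a boundary point this is because $k\ge3$ and
$\beta<1$.) The functions $f_j=u\circ\zeta_j$ have smooth minimal graphs over
$S$, and
\begin{equation}\label{e:sheets}
|f_j|+|z||\nabla f_j|\le C|z|^{1+\delta}\, .
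\end{equation}
We set
$$
m=\tfrac12(f_1+f_2)\, ,\qquad d=\tfrac12(f_1-f_2)\, .
$$

The area of the graph of $f$ is $\int F(z,f,\nabla f)$, where
$F(z,x_3,\xi)=|L(z,x_3)(-\xi,1)|$ and $L$ is a smooth matrix function with
$L(0)={\rm Id}$. Subtracting the Euler--Lagrange equations of $f_1$ and $f_2$
gives
\begin{equation}\label{e:lin}
{\rm div}\,(A\nabla d+Bd)\;=\;B\cdot\nabla d+cd\qquad\mbox{in $S$.}
\end{equation}
The coefficients are smooth and bounded in $S$, and $A(z)\to{\rm Id}$ as
$z\to0$. In particular the unique continuation principle applies: two minimal
graphs over a connected domain which agree on an open set are equal.

A branch point is called {\em false} if a neighborhood of it is mapped into a
smooth embedded minimal surface, and {\em true} otherwise.

\begin{lemma}\label{l:false}
If $d\equiv0$, then $X=(\zeta^k,f(\zeta^k))$ near $p$, where $f$ is smooth
in a full neighborhood of $0\in\CC$ and has minimal graph. In particular $p$
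is false.
\end{lemma}

\begin{proof}
A small circle $|\zeta|=\rho$ either lies in the image of the chart, or meets
it in an arc of angle $\pi+o(1)>2\pi/k$. So the set of small $\zeta\ne0$ for
which both $\zeta$ and $e^{2\pi i/k}\zeta$ are interior points is connected.
By unique continuation $u(e^{2\pi i/k}\zeta)=u(\zeta)$ on this set. Hence
$u(\zeta)=f(\zeta^k)$, where $f$ solves the minimal surface equation in a
punctured disk. By \eqref{e:normal}, $f$ is $C^1$ at the origin. It is
therefore a weak solution in the whole disk, and hence smooth.
\end{proof}

The total area of the two graphs $m\pm e$ is governed by the integrand
$$
G(z,e,\xi)=F(z,m+e,\nabla m+\xi)+F(z,m-e,\nabla m-\xi)-2F(z,m,\nabla m)\, ,
$$
which is even in $(e,\xi)$.

\begin{lemma}\label{l:G}
For every $\eta>0$ there are $r_\eta,C_\eta>0$ such that, for $z\in S$ with
$|z|<r_\eta$ and $|e|<r_\eta$,
\begin{align}
G(z,e,\xi)&\le(1+\eta)|\xi|^2+C_\eta e^2&&\mbox{for all $\xi$,}
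\label{e:upper}\\
G(z,e,\xi)&\ge(1-\eta)|\xi|^2-C_\eta e^2&&\mbox{for $|\xi|<r_\eta$.}
\label{e:lower}
\end{align}
\end{lemma}

\begin{proof}
By Taylor's formula,
$$
G(z,e,\xi)=\int_{-1}^1(1-|s|)\,D^2F(z,m+se,\nabla m+s\xi)
\big[(e,\xi),(e,\xi)\big]\,ds\, ,
$$
where $D^2F$ is the Hessian in $(x_3,\xi)$. For $(z,x_3)$ close to $0$ and
every $\xi$, the form of $F$ gives $F_{\xi\xi}\le(1+\eta/2){\rm Id}$,
$|F_{x_3\xi}|\le C$ and $|F_{x_3x_3}|\le C(1+|\xi|)$. If $\xi$ is small too,
then $F_{\xi\xi}\ge(1-\eta/2){\rm Id}$. Both claims follow from
\eqref{e:sheets} and Young's inequality.
\end{proof}

\subsection{Statement of the result}
\begin{theorem}\label{t:main2}
Let $X\in\cC(\Sigma,\Gamma)$ be a local minimizer.
\begin{itemize}
\item[(i)] Every branch point of $X$, in the interior or on the boundary, is
false. More precisely, $d\equiv0$ at each of them.
\item[(ii)] Assume that $\Sigma$ is orientable and $\partial\Sigma$ is
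connected. If $X$ is a least area surface, or if $M$ contains no closed
immersed minimal surface, then $X$ has no branch points.
\end{itemize}
\end{theorem}

Theorem \ref{t:main} is contained in (ii).

\section{Overview of the proof}\label{s:overview}

We keep the notation of Subsection \ref{ss:sheets}.

\subsection{The Twisting Lemma}
\begin{definition}\label{d:twist}
A {\em slit} is a simple $C^1$ arc $\sigma$ which starts at $0$ and is
otherwise contained in $S$. A function $e\in W^{1,2}(S\setminus\sigma)$ is
{\em twisted along $\sigma$} if it is continuous, tends to $0$ at the origin,
and extends continuously to each of the two banks of $\sigma$, with opposite
values on the two banks.
\end{definition}

If $e$ is twisted, the two graphs $m\pm e$ fit together into a surface which
has a branch point over the tip of the slit.

\begin{propos}[Twisting Lemma]\label{p:twist}
Assume that $d\not\equiv0$ and let $0<r<r_0$. Then there are a compact set
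$K\subset(S\cup\{0\})\cap\{|z|<r\}$, a slit $\sigma\subset K$ and a function
$e$ twisted along $\sigma$, such that $e=d$ outside $K$, $|e-d|\le r$ and
\begin{equation}\label{e:gain}
\int_S G(z,e,\nabla e)\;<\;\int_S G(z,d,\nabla d)\, .
\end{equation}
\end{propos}

\subsection{Surgery}
Let $U$ be the part of the chart where $|\zeta|\le\rho$, with $\rho$ small.
It is a closed topological disk. Given a slit $\sigma\subset\{|z|<\rho^k\}$,
oriented from the origin to its tip, set $\sigma_j=\zeta_j(\sigma)$. Thus
$\sigma_2=e^{2\pi i/k}\sigma_1$. Cut $U$ along $\sigma_1$ and $\sigma_2$ and,
using this rotation, glue
\begin{itemize}
\item the left bank of $\sigma_1$ to the right bank of $\sigma_2$;
\item the right bank of $\sigma_1$ to the left bank of $\sigma_2$.
\end{itemize}
Call $\tilde U$ the resulting surface. Its boundary is naturally identified
with $\partial U$.

\begin{lemma}\label{l:surgery}
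There is a biLipschitz homeomorphism $U\to\tilde U$ which is the identity on
$\partial U$.
\end{lemma}

\begin{proof}
The banks of the first pair are adjacent at the origin, since they bound the
wedge between $\sigma_1$ and $\sigma_2$. Gluing them closes a zip and does not
change the topology of the cut surface. After this, the banks of the second
pair are adjacent at the tip, and gluing them closes what is left of the cut.
So $\tilde U$ is a disk.

In the flat metric $|d\zeta|^2$, both $U$ and $\tilde U$ have piecewise $C^1$
boundary and finitely many cone points and corners, all with positive angle.
Indeed, the tip has angle $4\pi$, and the origin splits into a point of angle
$2\pi/k$ and a point of angle $\pi-2\pi/k$ (if $p\in\partial\Sigma$) or
$2\pi-2\pi/k$ (otherwise). Both surfaces are therefore biLipschitz to the
closed unit disk. The identification of their boundaries becomes a biLipschitz
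homeomorphism of the unit circle, which we extend radially.
\end{proof}

\subsection{Proof of Theorem \ref{t:main2}(i)}
Assume that $d\not\equiv0$ at the branch point $p$. Fix a small $\rho$ and
apply Proposition \ref{p:twist} with $r<\rho^k$. Define a map on $\tilde U$ by
$$
Y(\zeta)=\left\{
\begin{array}{ll}
(z,\,m(z)+e(z))&\mbox{if $\zeta=\zeta_1(z)$,}\\
(z,\,m(z)-e(z))&\mbox{if $\zeta=\zeta_2(z)$,}\\
X(\zeta)&\mbox{elsewhere.}
\end{array}\right.
$$
Since $e$ has opposite values on the two banks, $Y$ is continuous across the
seams. It has finite energy, by the conformal invariance of $E$, and it agrees
with $X$ on $\partial U$. By Lemma \ref{l:surgery} we can regard $Y$ as a
continuous $W^{1,2}$ map on $U$, without changing its area, and extend it by
$X$ to $\Sigma$.

Then $Y\in\cC(\Sigma,\Gamma)$ and $Y=X$ on $\partial\Sigma$. On $U$ both maps
take values close to $X(p)$, so $\sup\dist(X,Y)\to0$ as $\rho\to0$. Finally,
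$$
\Area(Y)-\Area(X)=\int_S\big(G(z,e,\nabla e)-G(z,d,\nabla d)\big)<0\, .
$$
This contradicts Definition \ref{d:local}. Hence $d\equiv0$, and Lemma
\ref{l:false} applies. \qed

\section{Proof of Proposition \ref{p:twist}. Part I: The cost of a
twist}\label{s:energy}

In this section and the next we treat the linear problem. We use the
half--plane $\HH$, with the point at infinity in the role of the branch point.
For $q\in\HH$ let $\sigma_q$ be the vertical ray $\{q+i\lambda:\lambda\ge0\}$.
A function on $\overline\HH\setminus\sigma_q$ is {\em twisted along
$\sigma_q$} if it has finite Dirichlet integral, is continuous, tends to $0$ at
infinity and extends continuously to the two banks with opposite values.

\begin{propos}\label{p:linear}
Let $V\not\equiv0$ be harmonic in $\HH$ and $C^1$ on $\overline\HH$. Assume
that, for some $b>1$,
\begin{equation}\label{e:decay}
|V(\kappa)|+(1+|\kappa|)|\nabla V(\kappa)|\le C(1+|\kappa|)^{-b}\, .
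\end{equation}
Then there are $q\in\HH$ and a bounded function $W$, twisted along $\sigma_q$,
such that $W=V$ on $\RR$ and $E(W)<E(V)$.
\end{propos}

Let $\phi=V|_\RR$. Then $V$ is the Poisson integral of $\phi$, and so
$\phi\not\equiv0$. Moreover,
\begin{equation}\label{e:mean}
\int_\RR\phi=\lim_{t\to\infty}\int_\RR\frac{t^2\phi(x)}{x^2+t^2}\,dx
=\lim_{t\to\infty}\pi t\,V(it)=0\, .
\end{equation}
For $q\in\HH$ and $x,x'\in\RR$, write $\theta=\arg(x-q)$ and
$\theta'=\arg(x'-q)$, with values in $]-\pi,0[$. Define
\begin{equation}\label{e:h}
K_q(x,x')=\frac{1-\cos(\theta-\theta')}{(x-x')^2}\, ,\qquad
h(q)=\iint K_q(x,x')\,\phi(x)\phi(x')\,dx\,dx'\, .
\end{equation}
With $t=\im q$ we have $d\theta/dx=t/|x-q|^2\le1/t$. Hence
\begin{equation}\label{e:Kbound}
0\le K_q\le\frac1{2t^2}\, ,
\end{equation}
and the integral in \eqref{e:h} converges absolutely.

\begin{lemma}\label{l:cost}
For every $q\in\HH$ there is a bounded function $W$, twisted along
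$\sigma_q$, with $W=\phi$ on $\RR$ and
$$
E(W)=E(V)+\frac1\pi\,h(q)\, .
$$
\end{lemma}

\begin{proof}
The map $\kappa\mapsto(\kappa-q)/(\kappa-\bar q)$ sends $\HH$ onto the unit
disk and $\sigma_q$ onto $[0,1[$. It sends $x\in\RR$ to $e^{i\vartheta}$,
where $\vartheta=2\theta+2\pi\in\,]0,2\pi[$. Set $\varphi(\vartheta)=\phi(x)$.
By \eqref{e:decay}, $\varphi$ is Lipschitz and vanishes at $0$ and $2\pi$.
Douglas' formula for the energy of a harmonic function gives
\begin{equation}\label{e:douglas}
E(V)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}
\frac{(\varphi-\varphi')^2}{4\sin^2(\Theta/2)}\,d\vartheta\,d\vartheta'\, ,
\end{equation}
where $\varphi=\varphi(\vartheta)$, $\varphi'=\varphi(\vartheta')$ and
$\Theta=\vartheta-\vartheta'$.

Let $\tilde W$ be the harmonic function on the unit disk with the Lipschitz
boundary values
$$
\tilde W(e^{i\vartheta/2})=\varphi(\vartheta)\, ,\qquad
\tilde W(-e^{i\vartheta/2})=-\varphi(\vartheta)\qquad(0\le\vartheta\le2\pi)\, .
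$$
It is odd, continuous on the closed disk, and vanishes at $\pm1$. Hence
$W(\varrho e^{i\vartheta})=\tilde W(\sqrt\varrho\,e^{i\vartheta/2})$, for
$0<\vartheta<2\pi$, defines a twisted function with the required boundary
values, and $E(W)=E(\tilde W)/2$. We apply Douglas' formula to $\tilde W$ and
separate the pairs of points which lie on the same half--circle from the
others. This gives
$$
E(W)=\frac1{2\pi}\iint\frac1{16}\left[
\frac{(\varphi-\varphi')^2}{\sin^2(\Theta/4)}+
\frac{(\varphi+\varphi')^2}{\cos^2(\Theta/4)}\right]d\vartheta\,d\vartheta'\, .
$$
Now $(\varphi+\varphi')^2=(\varphi-\varphi')^2+4\varphi\varphi'$ and
$\sin^{-2}(\Theta/4)+\cos^{-2}(\Theta/4)=4\sin^{-2}(\Theta/2)$. Comparing with
\eqref{e:douglas}, we get
$$
E(W)-E(V)=\frac1{2\pi}\iint\frac{\varphi\varphi'}{4\cos^2(\Theta/4)}\,
d\vartheta\,d\vartheta'\, .
$$
By M\"obius invariance,
$d\vartheta\,d\vartheta'/(4\sin^2(\Theta/2))=dx\,dx'/(x-x')^2$. Since
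$\Theta/2=\theta-\theta'$, it follows that
$$
\frac{d\vartheta\,d\vartheta'}{4\cos^2(\Theta/4)}
=\frac{4\sin^2(\Theta/4)}{(x-x')^2}\,dx\,dx'=2K_q(x,x')\,dx\,dx'\, .
\qedhere
$$
\end{proof}

\section{Proof of Proposition \ref{p:twist}. Part II: A Hopf
lemma}\label{s:hopf}

By Lemma \ref{l:cost}, Proposition \ref{p:linear} follows if $h$ is negative
somewhere.

\subsection{The equation}
Let $\Delta_\HH=t^2\Delta$ and $|\nabla\cdot|_\HH=t|\nabla\cdot|$ be the
Laplacian and the norm of the gradient in the hyperbolic metric of $\HH$.

\begin{lemma}\label{l:pde}
The function $h$ is smooth and nonconstant, and
\begin{equation}\label{e:pde}
\Delta_\HH h\;=\;|\nabla h|_\HH\, .
\end{equation}
\end{lemma}

\begin{proof}
We have
$$
\partial_q\theta=\frac{i}{2(x-q)}\, ,\qquad
\sin(\theta-\theta')=\frac{t\,(x-x')}{|x-q||x'-q|}\, .
$$
Therefore the derivative of the kernel is a product:
$$
\partial_qK_q(x,x')=-\frac{it}2\cdot\frac1{(x-q)|x-q|}\cdot
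\frac1{(x'-q)|x'-q|}\, .
$$
Since $\phi\in L^1$, we can differentiate under the integral sign and obtain
\begin{equation}\label{e:square}
\partial_qh=-\frac{it}2\,I(q)^2\, ,\qquad\mbox{where}\quad
I(q)=\int_\RR\frac{\phi(x)\,dx}{(x-q)|x-q|}\, .
\end{equation}
In particular $h$ is smooth and $|\nabla h|=2|\partial_qh|=t|I|^2$. Next,
$$
\im I=t\int_\RR\frac{\phi(x)\,dx}{|x-q|^3}=2t\,\partial_{\bar q}I\, ,
\qquad\partial_{\bar q}t=\frac i2\, .
$$
Hence
$$
\Delta h=4\,\partial_{\bar q}\partial_qh=I^2-4it\,I\,\partial_{\bar q}I
=I\,(I-2i\,\im I)=|I|^2\, .
$$
This proves \eqref{e:pde}. Finally, $t\,\im I(x+it)\to2\phi(x)$ as
$t\downarrow0$. So $I\not\equiv0$ and $h$ is not constant.
\end{proof}

\subsection{Proof of Proposition \ref{p:linear}}
Assume by contradiction that $h\ge0$ on $\HH$. We can view \eqref{e:pde} as a
linear equation with a locally bounded drift and no term of order zero. By the
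strong maximum principle, $h>0$ everywhere.

Let $\rho$ be the hyperbolic distance from $i$ and set
$$
\psi(\rho)=-\log\big(1-e^{-2\rho}\big)\;\ge\;e^{-2\rho}\, .
$$
Then $\psi'=-2/(e^{2\rho}-1)$ and $\psi''+\psi'\coth\rho=-\psi'=|\psi'|$. So
$\psi$ solves \eqref{e:pde} for $\rho>0$. Choose $c>0$ such that $h\ge c\psi$
on the circle $\{\rho=1\}$. We have
$$
\Delta_\HH(h-c\psi)=|\nabla h|_\HH-|c\nabla\psi|_\HH\le|\nabla(h-c\psi)|_\HH\, ,
$$
and thus $h-c\psi$ obeys the minimum principle on each annulus
$\{1\le\rho\le\Lambda\}$. On the outer circle it is at least
$-c\psi(\Lambda)$. Letting $\Lambda\to\infty$ we get $h\ge c\psi$ on
$\{\rho\ge1\}$. Since $\rho(it)=\log t$ for $t>1$,
\begin{equation}\label{e:hopf}
t^2h(it)\ge c\qquad\mbox{for all large $t$.}
\end{equation}

On the other hand, for $q=it$ and fixed $x\ne x'$, the ratio
$t(\theta-\theta')/(x-x')$ tends to $1$ as $t\to\infty$. Hence
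$t^2K_{it}\to1/2$ pointwise. By \eqref{e:Kbound}, dominated convergence and
\eqref{e:mean},
$$
\lim_{t\to\infty}t^2h(it)=\frac12\Big(\int_\RR\phi\Big)^2=0\, .
$$
This contradicts \eqref{e:hopf}. \qed

\section{Proof of Proposition \ref{p:twist}. Part III: Blow--up}
\label{s:blowup}

The function $d$ may vanish to infinite order at the origin, and it satisfies
no boundary condition. Its dilations about the origin need not have a nonzero
limit, however we normalize them. We therefore let a weighted maximum choose
both the center and the scale of the blow--up.

\subsection{Step 1. Choice of the scale}
By \eqref{e:beta} we can fix $a$ with $1<a<\beta(1+\delta)$. The map
$$
z(\tau)=i(-i\tau)^{-\beta}
$$
sends $\HH$ conformally onto the infinite sector which contains $S$, and
$|z|=|\tau|^{-\beta}$. For $R$ large, $\{\im\tau\ge R\}$ is mapped into
$S\cap\{|z|\le R^{-\beta}\}$. On this half--plane consider the function
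$$
(\im\tau-R)^a\,|d(z(\tau))|\, .
$$
It vanishes on the boundary. By \eqref{e:sheets} it is at most
$C|\tau|^{a-\beta(1+\delta)}$, and so it tends to $0$ at infinity. By unique
continuation it is not identically zero. Hence it has a positive maximum at a
point $\tau_R=x_R+i(R+t_R)$ with $t_R>0$. For $\omega\in\HH$ set
$$
z_R(\omega)=z(x_R+iR+t_R\omega)\, ,\qquad \eps_R=d(z(\tau_R))\, ,\qquad
v_R=\frac{d\circ z_R}{\eps_R}\, .
$$
Then $\eps_R\to0$ as $R\to\infty$, and
\begin{equation}\label{e:vR}
v_R(i)=1\, ,\qquad|v_R(\omega)|\le(\im\omega)^{-a}\quad\mbox{on $\HH$.}
\end{equation}

\subsection{Step 2. The limit}
For $\tau=x_R+iR+t_R\omega$ we have $|\tau|\ge\max\{R,t_R\im\omega\}$.
Therefore
$$
|z_R'(\omega)|=\beta t_R|\tau|^{-\beta-1}\le\frac{R^{-\beta}}{\im\omega}\, .
$$
Since $z_R$ is conformal, $v_R$ solves an equation of the form \eqref{e:lin}
with coefficients $A_R$, $B_R$, $c_R$ such that
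$$
\sup_\HH\big(|A_R-{\rm Id}|+(\im\omega)|B_R|+(\im\omega)^2|c_R|\big)\to0
\qquad\mbox{as $R\to\infty$.}
$$
By \eqref{e:vR} and Caccioppoli's inequality,
\begin{equation}\label{e:cacc}
\int_{|\omega'-\omega|<\im\omega/2}|\nabla v_R(\omega')|^2
\le C(\im\omega)^{-2a}\, ,
\end{equation}
with $C$ independent of $\omega$ and $R$. By the interior H\"older estimate,
along a sequence $R\to\infty$ the functions $v_R$ converge locally uniformly,
and weakly in $W^{1,2}_{loc}$, to a harmonic function $v$. Caccioppoli's
inequality for $v_R-v$ shows that the convergence is strong in
$W^{1,2}_{loc}(\HH)$. The limit satisfies \eqref{e:vR}, and hence
$|\nabla v|\le C(\im\omega)^{-a-1}$.

\subsection{Step 3. Restriction to a cone}
Fix $\gamma<1$ with $b:=a\gamma>1$, and for $\kappa\in\overline\HH$ let
$$
\omega(\kappa)=i(1-i\kappa)^\gamma\, .
$$
This map is conformal and injective, $\omega(0)=i$, and
\begin{equation}\label{e:cone}
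\im\omega(\kappa)\ge\cos(\gamma\pi/2)\,|1-i\kappa|^\gamma\, ,\qquad
\frac{|\omega'(\kappa)|}{\im\omega(\kappa)}\le\frac C{1+|\kappa|}\, .
\end{equation}
Set $V=v\circ\omega$ and $V_R=v_R\circ\omega$. Then $V(0)=1$ and $V$ satisfies
\eqref{e:decay}. Moreover,
\begin{equation}\label{e:VR}
|V_R|\le C(1+|\kappa|)^{-b}\, ,\qquad
\int_{\HH\cap\{T<|\kappa|<2T\}}|\nabla V_R|^2\le CT^{-2b}
\quad\mbox{for $T\ge1$.}
\end{equation}
The second bound follows from \eqref{e:cacc}, because by \eqref{e:cone} the
image of the half--annulus is covered by a bounded number of the disks which
appear there, with $\im\omega$ comparable to $T^\gamma$. Combining
\eqref{e:VR} with the local convergence of Step 2, we get
\begin{equation}\label{e:strong}
\int_\HH\left(|\nabla(V_R-V)|^2+\frac{(V_R-V)^2}{(1+|\kappa|)^2}\right)\to0\, .
\end{equation}

\subsection{Step 4. The competitor}
Let $q$ and $W$ be given by Proposition \ref{p:linear} applied to $V$. The
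function
$$
\chi(\kappa)=\frac{\dist(\kappa,\sigma_q)}{\dist(\kappa,\sigma_q)+\im\kappa}
$$
vanishes on $\sigma_q$, equals $1$ on $\RR$ and satisfies
$|\nabla\chi|\le C/(1+|\kappa|)$. Define
$$
W_R=W+\chi\,(V_R-V)\, .
$$
Then $W_R$ is twisted along $\sigma_q$, it equals $V_R$ on $\RR$, and it is
bounded uniformly in $R$. By \eqref{e:strong},
\begin{equation}\label{e:limits}
E(W_R)\to E(W)\, ,\qquad E(V_R)\to E(V)\, .
\end{equation}

We now go back to the sector through the conformal map $Z_R=z_R\circ\omega$,
that is,
$$
Z_R(\kappa)=i\big(R-ix_R+t_R(1-i\kappa)^\gamma\big)^{-\beta}\, .
$$
The set $K=Z_R(\overline\HH)\cup\{0\}$ is a compact subset of
$(S\cup\{0\})\cap\{|z|\le R^{-\beta}\}$. The formula shows that the tangent to
$Z_R(\sigma_q)$ becomes vertical as one approaches the origin. So
$\sigma=Z_R(\sigma_q)\cup\{0\}$ is a slit. Define
$$
e=\eps_R\,W_R\circ Z_R^{-1}\quad\mbox{on $K$,}\qquad e=d\quad
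\mbox{on $S\setminus K$.}
$$
Since $d=\eps_RV_R\circ Z_R^{-1}$ on $K$, the function $e$ is twisted along
$\sigma$. On $K$ we have $|e|+|d|\le C|\eps_R|$ and
$|\nabla d|\le CR^{-\beta\delta}$, and the area of $K$ is at most
$\pi R^{-2\beta}$.

Fix $\eta>0$ with $(1+\eta)E(W)<(1-\eta)E(V)$. For $R$ large we apply
\eqref{e:upper} to $e$ and \eqref{e:lower} to $d$. By the conformal invariance
of $E$,
\begin{multline*}
\int_S\big(G(z,e,\nabla e)-G(z,d,\nabla d)\big)\\
\le\eps_R^2\Big((1+\eta)E(W_R)-(1-\eta)E(V_R)+CC_\eta R^{-2\beta}\Big)\, .
\end{multline*}
By \eqref{e:limits}, the right hand side is negative for large $R$ in our
sequence. For such $R$ we also have $K\subset\{|z|<r\}$ and $|e-d|\le r$. This
completes the proof of Proposition \ref{p:twist}. \qed

\section{False branch points}\label{s:false}

Here we prove Theorem \ref{t:main2}(ii). By part (i), Lemma \ref{l:false}
applies at every branch point. Fix an orientation of $\Sigma$.

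\subsection{The quotient surface}
Let $\cG$ be the space of germs of oriented smooth embedded minimal surfaces
in $M$, with the usual topology of a space of germs. By unique continuation it
is Hausdorff. Its components are Riemann surfaces, and the map
$\iota:\cG\to M$ which sends a germ to its base point is a conformal minimal
immersion.

Near each interior point, $X$ is an orientation preserving branched covering
of an embedded minimal disk. So $X=\iota\circ\pi$, where
$\pi:{\rm int}\,\Sigma\to\cG$ is holomorphic and open. By Lemma \ref{l:false},
$\pi$ extends continuously to a neighborhood of each boundary branch point
$p$, and the interior points near $p$ cover a punctured neighborhood of
$\pi(p)$. Hence
$$
\Sigma'=\pi({\rm int}\,\Sigma)\cup
\{\pi(p):\mbox{$p$ is a boundary branch point}\}
$$
is a connected open subset of $\cG$.

Let $\mathcal Z$ be the set of interior points which have the same image under
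$\pi$ as some other interior point. The set
$\mathcal A=\overline{\mathcal Z}\cap\partial\Sigma$ is closed and contains the
boundary branch points.

\begin{lemma}\label{l:clopen}
A point $p\in\partial\Sigma$ belongs to $\mathcal A$ if and only if $\pi$
extends continuously to a neighborhood of $p$, with values in $\Sigma'$.
\end{lemma}

\begin{proof}
Both conditions hold at a branch point. So assume that $p$ is not one.

Let $p\in\mathcal A$. There are interior points $p_j\ne p_j'$ with
$\pi(p_j)=\pi(p_j')$, $p_j\to p$ and $p_j'\to p'$. Then $X(p')=X(p)$. If $p'$
were on the boundary, it would equal $p$, and this is impossible because $X$ is
injective near $p$. So $p'$ is interior. Let $D$ be an embedded minimal disk
which represents $\pi(p')$. For $j$ large, $X$ maps a neighborhood of $p_j$
into $D$, preserving the orientation. It follows that $D$ is tangent to the
image of $dX(p)$. Near $X(p)$, the disk $D$ and the image of a neighborhood of
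$p$ are thus graphs over the same plane. By unique continuation, the second is
contained in the first. This gives the extension.

Conversely, assume that $\pi$ extends and $\pi(p)\in\Sigma'$. Since $X$ is
injective on $\partial\Sigma$, we have $\pi(p)=\pi(p')$ for an interior point
$p'$. As $\pi$ is open at $p'$, all interior points close to $p$ belong to
$\mathcal Z$.
\end{proof}

So $\mathcal A$ is also open, and it is either empty or all of
$\partial\Sigma$.

\subsection{First case: $\mathcal A$ is empty}
There are no boundary branch points. Moreover
$\pi:{\rm int}\,\Sigma\to\Sigma'$ is proper. Otherwise there would be interior
points $p_j\to p\in\partial\Sigma$ with $\pi(p_j)\to\pi(p')$ for an interior
$p'$, and the openness of $\pi$ would give $p\in\mathcal A$. So $\pi$ has a
finite degree. The points close to $\partial\Sigma$ are neither branch points
nor in $\mathcal Z$, and hence the degree is $1$. Thus $X$ has no branch points
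at all.

\subsection{Second case: $\mathcal A=\partial\Sigma$}
Now $\pi:\Sigma\to\Sigma'$ is continuous and onto. So $\Sigma'$ is compact and
$\iota|_{\Sigma'}$ is a closed immersed minimal surface. If $M$ contains no
such surface, we are done.

Assume then that $X$ is a least area surface. The map $\pi$ sends
$\partial\Sigma$ homeomorphically onto a $C^1$ Jordan curve
$\Gamma'\subset\Sigma'$. The degree of $\pi$ is locally constant on
$\Sigma'\setminus\Gamma'$ and jumps by one across $\Gamma'$. Hence $\Gamma'$
divides $\Sigma'$ into two domains $\Omega_+$ and $\Omega_-$, over which the
degrees are $N+1$ and $N$. Since $\pi$ is holomorphic and onto, $N\ge1$. It
follows that
$$
\Area(X)=(N+1)\Area(\Omega_+)+N\Area(\Omega_-)>\Area(\Omega_+)\, .
$$

Glue $\overline\Omega_-$ to $\Sigma$ along the boundary by means of $\pi$. We
get a closed oriented surface with a map of degree $N+1$ onto $\Sigma'$. A map
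of nonzero degree is injective on real cohomology, and so
$$
\gen(\Sigma)+\gen(\Omega_-)\ge\gen(\Sigma')=\gen(\Omega_+)+\gen(\Omega_-)\, .
$$
Thus $\gen(\Omega_+)\le\gen(\Sigma)$. Collapsing the extra handles of $\Sigma$
to a point, we obtain a Lipschitz map $\Sigma\to\overline\Omega_+$ which is a
homeomorphism on the boundary and covers almost every point once. Its
composition with $\iota$ belongs to $\cC(\Sigma,\Gamma)$ and has less area than
$X$. So this case does not occur. \qed

\section{Finiteness, and considerations on the hypotheses}\label{s:discuss}

\subsection{Proof of Corollary \ref{c:finite}}
We recall Tomi's argument \cite{To}. Fix an orientation of $\Gamma$. The least
area disks, normalized by a three point condition, form a compact set in
$C^\infty$, by the Courant--Lebesgue lemma and the boundary estimates in
Chapter 2 of \cite{DHT}. By Theorem \ref{t:main} they are immersions. We regard
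them as a compact set $\mathcal M$ of smooth immersions of the closed disk,
modulo orientation preserving diffeomorphisms.

Let $X\in\mathcal M$ have unit normal $\nu$. The elements of $\mathcal M$ close
to $X$ are normal graphs $X+u\nu$, where $u$ is small in $C^{2,1/2}$ and
vanishes on the boundary. The mean curvature of $X+u\nu$ is a real analytic
function of $u$, with values in $C^{0,1/2}$. Since $X$ is stable, the kernel of
its linearization is either trivial or spanned by a function $\varphi$ which is
positive in the interior. In the first case $X$ is isolated in $\mathcal M$. In
the second, the Lyapunov--Schmidt reduction identifies the small solutions with
the zeros of a real analytic function on a curve $u_s=s\varphi+o(s)$. So either
$X$ is isolated, or all the surfaces $X+u_s\nu$ are minimal. These have then
the same area as $X$, and they are non--isolated points of $\mathcal M$.

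The non--isolated points form a compact set. If it is not empty, the algebraic
volume $\frac13\int X\cdot(X_x\times X_y)$ attains its maximum on it at some
$X$. But the derivative of the volume of $X+u_s\nu$ at $s=0$ is
$\pm\int_X\varphi\ne0$. Hence $\mathcal M$ is discrete, and therefore finite.
\qed

\subsection{The regularity of the curve}
Theorem \ref{t:main} is false for $C^1$ curves. Let $D\subset\HH$ be a small
disk tangent to the real axis at $0$, and let $f$ be a primitive of
$-1/\log(-iw)$ on $D$. Then $\re f'>0$, so $f$ is injective. Both $f'$ and
$\arg f'$ extend continuously to $\overline D$. Hence $f$ is a $C^1$ conformal
parametrization of a plane domain bounded by a $C^1$ curve, and it has least
area. However, $f'(0)=0$.

\subsection{The codimension}
The holomorphic map $w\mapsto(w^3,\exp(-w^{-1/2}))$, on a suitable domain of
the right half--plane, is a least area disk in $\RR^4$ with $C^\infty$ boundary
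and a boundary branch point, see \cite{W1} and \cite{W2}. The step of our proof
which uses codimension one is Lemma \ref{l:pde}. If $d$ has several components,
the same computation gives
$$
\Delta h=\sum_j|I_j|^2\, ,\qquad |\nabla h|=t\,\Big|\sum_jI_j^2\Big|\, .
$$
The second sum may cancel, and then $h$ is no longer a supersolution of
\eqref{e:pde}.

\appendix

\section{Proof of Lemma \ref{l:normal}}\label{a:normal}

Choose a conformal coordinate $w=x+iy$ centered at $p$, which ranges over a
disk, or over a half--disk $\{y\ge0\}$ if $p\in\partial\Sigma$. Choose
coordinates on $M$ centered at $X(p)$ in which the metric is euclidean at the
origin. The function $\Phi=\partial_wX$, with values in $\CC^3$, is continuous.
Since $X$ is harmonic, $|\partial_{\bar w}\Phi|\le C|\Phi|$ in the interior.

\medskip

{\bf Step 1. Reflection.} If $p$ is interior, set $\Psi=\Phi$. Otherwise, the
unit tangent $T$ of $\Gamma$ at $X(x)$ is a $C^{0,\alpha}$ function of $x$.
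Complete it to a $C^{0,\alpha}$ orthonormal frame, and let $O(x)$ be the real
matrix which gives the components of a vector in this frame. On the real axis
$X_x$ is parallel to $T$, and by conformality $X_y$ is orthogonal to $T$. So
the first component of $O\Phi$ is real there, and the other two are imaginary.

Extend $O$ to the half--disk by mollifying it at scale $y$. The extension is
of class $C^{0,\alpha}$, is invertible near $0$, and satisfies
$|\nabla O|\le Cy^{\alpha-1}$. Set $\Psi=O\Phi$ for $y\ge0$, and
$\Psi(w)={\rm diag}(1,-1,-1)\,\overline{\Psi(\bar w)}$ for $y<0$.

In both cases $\Psi$ is continuous on a disk $D_r$ of radius $r$ about $0$. Off
the real axis it is smooth and satisfies $\partial_{\bar w}\Psi=P\Psi$, for a
measurable matrix $P$ with $|P|\le C|y|^{\alpha-1}$.

\medskip

{\bf Step 2. Factorization.} The integral of $|P|$ over any disk of radius $s$
is at most $Cs^{1+\alpha}$. Let
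$\mathcal Tf(w)=\frac1\pi\int_{D_r}f(w')(w-w')^{-1}$ be the Cauchy transform.
Summing over dyadic annuli we get, for every bounded matrix function $Q$,
$$
\sup|\mathcal T(QP)|\le Cr^\alpha\sup|Q|\, ,\qquad
[\mathcal T(QP)]_{C^{0,\alpha}}\le C\sup|Q|\, .
$$
For $r$ small, the contraction principle gives an invertible
$Q\in C^{0,\alpha}$ with $Q={\rm Id}-\mathcal T(QP)$. Then
$\partial_{\bar w}Q=-QP$, and $Q\Psi$ is holomorphic off the real axis. Being
continuous, it is holomorphic in $D_r$.

Applied at interior points, this shows that the interior of $\{dX=0\}$ is
closed in ${\rm int}\,\Sigma$. It is therefore empty, since $X$ is not
constant. Hence $Q\Psi$ vanishes at $0$ to some finite order $k-1\ge0$, and
$$
\Phi=w^{k-1}\,\Xi(w)\, ,\qquad\Xi\in C^{0,\alpha}\, ,\qquad\Xi(0)\ne0\, .
$$

\medskip

{\bf Step 3. The chart.} By conformality, $\re\Xi(0)$ and $\im\Xi(0)$ are
orthogonal and have the same length. After an orthogonal change of the
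coordinates on $M$ and a dilation of $w$, we can assume that
$\Xi(0)=\frac k2(1,-i,0)$. If $p\in\partial\Sigma$, then
$X_x=2x^{k-1}\re\Xi(x)$ on the real axis. As the boundary parametrization is
monotone, $k$ is odd. For $Z=X^1+iX^2$ we get
$$
dZ=kw^{k-1}dw+O(|w|^{k-1+\alpha})\, ,\qquad dX^3=O(|w|^{k-1+\alpha})\, .
$$
Thus $\zeta=w\,(Z/w^k)^{1/k}$ satisfies $d\zeta=dw+O(|w|^\alpha)$. It is a
$C^1$ chart near $p$ with $Z=\zeta^k$, and all the claims follow. \qed

\begin{thebibliography}{AFNN}

\bibitem[AFNN]{AFNN} L. Abatangelo, V. Felli, B. Noris and M. Nys,
{\em Sharp boundary behavior of eigenvalues for Aharonov--Bohm operators with
varying poles}, J. Funct. Anal. 273 (2017).

\bibitem[AS]{AS} F. J. Almgren and L. Simon, {\em Existence of embedded
solutions of Plateau's problem}, Ann. Scuola Norm. Sup. Pisa 6 (1979),
447--495.

\bibitem[A]{A} H. W. Alt, {\em Verzweigungspunkte von $H$--Fl\"achen I, II},
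Math. Z. 127 (1972), 333--362; Math. Ann. 201 (1973), 33--55.

\bibitem[DP]{DP} C. De Lellis and F. Pellandini, {\em Genus bounds for minimal
surfaces arising from min-max constructions}, J. Reine Angew. Math. 644 (2010),
47--99.

\bibitem[DHT]{DHT} U. Dierkes, S. Hildebrandt and A. J. Tromba,
{\em Regularity of minimal surfaces}, Grundlehren Math. Wiss. 340, Springer,
2010.

\bibitem[G1]{G1} R. Gulliver, {\em Regularity of minimizing surfaces of
prescribed mean curvature}, Ann. of Math. 97 (1973), 275--305.

\bibitem[G2]{G2} R. Gulliver, {\em Branched immersions of surfaces and
reduction of topological type II}, Math. Ann. 230 (1977), 25--48.

\bibitem[G3]{G3} R. Gulliver, {\em A minimal surface with an atypical boundary
branch point}, in: Differential geometry, Pitman Monogr. Surveys Pure Appl.
Math. 52, 1991, 211--228.

\bibitem[GL]{GL} R. Gulliver and F. D. Lesley, {\em On boundary branch points
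of minimizing surfaces}, Arch. Rational Mech. Anal. 52 (1973), 20--25.

\bibitem[GOR]{GOR} R. Gulliver, R. Osserman and H. L. Royden, {\em A theory of
branched immersions of surfaces}, Amer. J. Math. 95 (1973), 750--812.

\bibitem[HS]{HS} R. Hardt and L. Simon, {\em Boundary regularity and embedded
solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979),
439--486.

\bibitem[HW]{HW} P. Hartman and A. Wintner, {\em On the local behavior of
solutions of non-parabolic partial differential equations}, Amer. J. Math. 75
(1953), 449--476.

\bibitem[HH]{HH} E. Heinz and S. Hildebrandt, {\em Some remarks on minimal
surfaces in Riemannian manifolds}, Comm. Pure Appl. Math. 23 (1970), 371--377.

\bibitem[J]{J} J. Jost, {\em Conformal mappings and the Plateau--Douglas
problem in Riemannian manifolds}, J. Reine Angew. Math. 359 (1985), 37--54.

\bibitem[K]{K} D. Ketover, {\em Genus bounds for min-max minimal surfaces},
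J. Differential Geom. 112 (2019), 555--590.

\bibitem[Ki]{Ki} D. Kinderlehrer, {\em The boundary regularity of minimal
surfaces}, Ann. Scuola Norm. Sup. Pisa 23 (1969), 711--744.

\bibitem[MW]{MW} M. Micallef and B. White, {\em The structure of branch points
in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995),
35--85.

\bibitem[N]{N} J. C. C. Nitsche, {\em The boundary behavior of minimal
surfaces. Kellogg's theorem and branch points on the boundary}, Invent. Math. 8
(1969), 313--333.

\bibitem[O]{O} R. Osserman, {\em A proof of the regularity everywhere of the
classical solution to Plateau's problem}, Ann. of Math. 91 (1970), 550--569.

\bibitem[To]{To} F. Tomi, {\em On the local uniqueness of the problem of least
area}, Arch. Rational Mech. Anal. 52 (1973), 312--318.

\bibitem[Tr]{Tr} A. J. Tromba, {\em A theory of branched minimal surfaces},
Springer Monogr. Math., 2012.

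\bibitem[WZ]{WZ} Z. Wang and X. Zhou, {\em Existence of two embedded minimal
spheres in $S^3$ with an arbitrary metric}, arXiv:2607.08631.

\bibitem[W1]{W1} B. White, {\em Classical area minimizing surfaces with
real-analytic boundaries}, Acta Math. 179 (1997), 295--305.

\bibitem[W2]{W2} B. White, {\em Lectures on minimal surface theory}, in:
Geometric analysis, IAS/Park City Math. Ser. 22, Amer. Math. Soc., 2016,
387--438.

\end{thebibliography}

\end{document}
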